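\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\uL}{\underline{L}}
\newcommand{\uth}{\underline{\theta}}
\newcommand{\ve}{\varepsilon}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\huge The characteristic Cauchy problem for the Einstein equations with free data on a light-cone\par}
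\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In every spacetime dimension $n+1\geq4$, we solve the vacuum Einstein equations for data on a light-cone, with no compatibility condition at the vertex. The datum is a one-parameter family of conformal structures on the sphere. We only require that, near the vertex, it be close to the round structure in a scale-invariant norm. It need not have a limit there and it may be large elsewhere. We construct a development along the whole cone. When the datum is small everywhere, the solution fills the interior of the cone and is unique in its gauge; for an infinite cone it is future causally geodesically complete. Data periodic in $\log r$ produce discretely self-similar vacuum spacetimes with a singular vertex. The proof uses energy estimates with weights that are singular on the cone and depend on the component of the metric.
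\end{abstract}

\tableofcontents

\section{Introduction}

The characteristic Cauchy problem, also called the Goursat problem, has a particular appeal in general relativity. On a null hypersurface the constraints are ordinary differential equations along the generators, so the gravitational field can be described by unconstrained quantities, a point of view developed by R. Penrose \cite{Pe}. On a light-cone, the datum is a family $\gamma(r)$ of conformal structures on the sphere of null directions. The whole difficulty is concentrated at the vertex, where the hypersurface and the constraints are both singular.

For linear fields there is a satisfactory theory. F.G. Friedlander \cite{Fr} gave integral formulae for scalar waves, L. H\"ormander \cite{Ho} solved the problem for all finite energy data, and D. H\"afner and J.-P. Nicolas \cite{HN} identified the data of $L^2$ and $H^1$ Dirac fields on a light-cone. For the Einstein equations, A. Rendall \cite{Re} treated two intersecting null hypersurfaces and J. Luk \cite{Lu} extended the solution along their whole length. On a cone, Y. Choquet-Bruhat, P.T. Chru\'sciel and J.M. Mart\'in-Garc\'ia \cite{CCM,CCM2} analysed the constraints and obtained existence for special data, using the theorems of F. Cagnac \cite{Ca} and M. Dossa \cite{Do} on quasilinear wave equations. The general existence theorem available at present is due to Chru\'sciel \cite{Ch}. It produces a smooth solution near the vertex when the datum is induced on the cone by a smooth spacetime metric.

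Such data are not free. Each coefficient of their Taylor expansion in $r$ is a polynomial of bounded degree in the direction, which means infinitely many conditions at the vertex. The approach of \cite{HN} suggests a different question: once the vertex is blown up to a sphere, which data on the resulting cylinder have a development, if we do not insist that it be smooth? To our knowledge this was open even for data that are smooth on the closed cylinder. Cones with a singular vertex have been filled in for self-similar data: by C.R. Graham and J.M. Lee \cite{GL} when $\gamma$ is independent of $r$ and $n\geq4$, and by Y. Shlapentokh-Rothman \cite{SR} when $n=3$, for the special twisted self-similar data used to construct naked singularities. Global results for small data, such as those of O. Graf \cite{Gr} for spacelike-characteristic data and of D. Shen \cite{Sh} for spacelike data with borderline decay, start from a regular spacelike slice through the centre.

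We answer the question at the level of regularity that is critical for the scaling of the equations. Our only hypothesis is that $\gamma$ differs from the round metric by a small bounded quantity near $r=0$, together with finitely many of its derivatives along $r\partial_r$ and along the sphere. If this holds on the whole cone, we solve the equations in its whole interior (theorem \ref{T1}). In general we solve them in a one-sided neighbourhood of the whole cone (theorem \ref{T2}). In dimension $3+1$, it follows that \emph{every} smooth family of conformal structures on the blown-up cone has a vacuum development. Theorem \ref{T3} describes the solutions for an infinite cone.

The main difficulty is that, for such data, the derivative of the metric transverse to the cone should not be expected to be bounded when $n=3$, while the equations are quadratic in it. We allow it to grow like a small negative power of the distance to the cone, with one exponent for the components tangent to the hyperboloids $t^2-r^2=\mathrm{const}$ and twice that exponent for the others. The Einstein equations have exactly the structure needed for these two weights to close. Several ingredients are borrowed. The structure in question is a form of the weak null condition of H. Lindblad and I. Rodnianski \cite{LR}, and we use the gauge condition to control the principal symbol as they do. Our multiplier is a singular version of S. Alinhac's ghost weight \cite{Al}. Conormal spaces with component-dependent weights were used at null infinity by P. Hintz and A. Vasy \cite{HV}. We compute the gauge source from the metric on the cone as in Chru\'sciel and T.-T. Paetz \cite{CP}, and obtain smooth approximate solutions by Rendall's reduction to a Cauchy problem.

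The material is arranged in the following way:
\begin{itemize}
\item section \ref{Back} recalls the reduced Einstein equations and the facts we use about the ordinary Cauchy problem;
\item section \ref{Frame} introduces the data, the constraints, the gauge and the function spaces;
\item the three theorems are stated in section \ref{Res} and proved in section \ref{Pro};
\item appendix \ref{AppA} deals with the constraints and with data that are trivial near the vertex, and appendix \ref{AppB} contains the algebra of the quadratic terms.
\end{itemize}

{\bf Notations.} We work on $\R_t\times\R^n_x$, $n\geq3$, with $r=|x|$ and the Minkowski metric $\eta$ of signature $-+\dots+$. Indices $a,b,\dots$ run from $0$ to $n$ and $i,j$ from $1$ to $n$; capital indices refer to coordinates on $S^{n-1}$. Vector fields and norms are applied to spacetime tensors through their Cartesian components. We fix once and for all
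\[ N\geq n+4,\qquad 0<\sigma\leq 1/8 .\]
Unless otherwise stated, constants, including those implicit in $\lesssim$, depend only on $n,N,\sigma$.

\section{Geometrical background}\label{Back}

\subsection{The reduced equations}

For a Lorentzian metric $g$, put $\Gamma_{abc}=\frac12(\partial_bg_{ac}+\partial_cg_{ab}-\partial_ag_{bc})$ and $\Gamma_a=\Gamma_a[g]=g^{bc}\Gamma_{abc}$. The Ricci tensor is given by the classical formula (see for instance \cite{LSKOR})
\begin{equation}\label{Ricci}
R_{ab}=-\tfrac12g^{cd}\partial_c\partial_dg_{ab}+\nabla_{(a}\Gamma_{b)}+t^{-2}Q_{ab},\qquad
Q_{ab}:=t^2g^{cd}g^{ef}\big(\partial_eg_{ca}\partial_fg_{db}-\Gamma_{ace}\Gamma_{bdf}\big).
\end{equation}
Given a $1$-form $W$, we want to solve
\begin{equation}\label{Ein}
\Ric(g)=0,\qquad \Gamma[g]=W .
\end{equation}
Put $\Upsilon=\Gamma[g]-W$ and $\cE(g)_{ab}=R_{ab}-\nabla_{(a}\Upsilon_{b)}$. The reduced equation $\cE(g)=0$ follows from \eqref{Ein} and reads
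\begin{equation}\label{Red}
\cP g_{ab}=2Q_{ab}+2t^2\nabla_{(a}W_{b)},\qquad \cP:=t^2g^{cd}\partial_c\partial_d .
\end{equation}
If $\cE(g)=0$, the contracted Bianchi identity gives
\begin{equation}\label{Bianchi}
\nabla^b\nabla_b\Upsilon_a+R_a{}^b\Upsilon_b=0 .
\end{equation}

\subsection{The ordinary Cauchy problem}\label{Classical}

The equation $\cE(g)=f$ is a system of quasilinear wave equations. We use the following standard facts (see \cite{HoBook,Ri}), for smooth $W$, $f$ and smooth Cauchy data that are trivial for large $|x|$, the slices $t=\mathrm{const}$ being spacelike.
\begin{itemize}
\item There is a smooth local solution. It is unique in any region whose lateral boundary is an outflow boundary, spacelike or null.
\item A solution on a slab, or on a region with spacelike lateral outflow boundary, continues to later times as long as it stays bounded in $C^2$ and uniformly hyperbolic.
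\item (Cauchy stability.) If a smooth solution exists on a compact time interval, so does the solution for any $C^\infty$-small perturbation of $f$ supported in a fixed compact set.
\end{itemize}

\section{Geometrical framework}\label{Frame}

\subsection{The cone and its vector fields}

We denote the cone without its vertex by $\cC=\{t=r>0\}$ and put $K_T=\{r<t<T\}$. We set
\[ y=x/t,\qquad q=t^2-r^2,\qquad \rho=q/t^2=1-|y|^2,\qquad k=\d q/2t=\d t-y_i\d x^i .\]
The vector fields $e_i=\partial_i+y_i\partial_t$ span the kernel of $k$. We write $\bar\partial\phi=(e_1\phi,\dots,e_n\phi)$ and
\[ S=t\partial_t+x^i\partial_i,\qquad B_i=te_i,\qquad D=t\partial_t .\]
The letter $Z$ stands for any of the fields $S,B_1,\dots,B_n$, which are tangent to $\cC$, and $Z^I$ for a product of $|I|$ of them. With the convention $B_0=0$,
\begin{equation}\label{VF}
\begin{gathered}
t\partial_a=k_aD+B_a,\qquad \rho D=S-y^iB_i,\qquad S\rho=0,\qquad B_i\rho=-2y_i\rho,\\
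[S,B_i]=0,\qquad [B_i,B_j]=y_iB_j-y_jB_i .
\end{gathered}
\end{equation}
The \emph{tangential part} of a symmetric $2$-tensor $P$ is $P^\top=P(e_i,e_j)\,\d x^i\otimes\d x^j$. Since $(k,\d x^i)$ is the coframe dual to $(\partial_t,e_i)$, there is a $1$-form $\xi$, linear in $P$, such that
\begin{equation}\label{Split}
P=P^\top+k\otimes\xi+\xi\otimes k .
\end{equation}

\subsection{Free data}

Let $\mathring\gamma$ be the round metric on $S^{n-1}$. We represent a conformal structure by its unique metric having the volume form of $\mathring\gamma$.

\begin{definition}
Let $0<R\leq\infty$. A free datum is a smooth family $\gamma(r)$, $0<r<R$, of Riemannian metrics on $S^{n-1}$ with the volume form of $\mathring\gamma$. For $T\leq R$ we put
\[ \|\gamma\|_T:=\sum_{j+m\leq N+4}\ \sup_{(0,T)\times S^{n-1}}\big|(r\partial_r)^j\mathring\nabla^m(\gamma-\mathring\gamma)\big|_{\mathring\gamma}. \]
\end{definition}

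We look for a vacuum metric for which $\cC$ is null with induced degenerate metric $r^2\gamma$. Thus $r$ is an area radius. It is a coordinate along the generators of any light-cone as long as the expansion is positive. The quantity $\|\gamma\|_\infty$ is invariant under the scaling $\gamma(r)\mapsto\gamma(\Lambda r)$.

Fix a smooth function $0\leq\zeta\leq1$, supported in $(1/2,2)$ and equal to $1$ near $1$. On $\{0<t<R\}$ we define the reference metric
\[ g_0=\eta+\zeta(|y|)\,r^2\big(\gamma(t)-\mathring\gamma\big). \]
It is Lorentzian, and since the perturbation is purely angular,
\begin{equation}\label{g0k}
g_0^{-1}k=\eta^{-1}k=-S/t .
\end{equation}
We shall require that all components of $g$ agree with those of $g_0$ on $\cC$.

\subsection{Constraint equations on the cone}

On $\cC$, put $L=\partial_t+\partial_r$ and $\uL=\partial_t-\partial_r$, so that $S=rL$. Put $\bar g=r^2\gamma$. The null second fundamental form, seen as an endomorphism, and its trace are
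\[ \chi=r^{-1}(1+\hat\chi),\qquad \hat\chi=\tfrac12\gamma^{-1}r\partial_r\gamma,\qquad \theta=(n-1)/r .\]
Let $g$ be smooth up to $\cC$ and equal to $g_0$ there. Define $\kappa[g]$, $\varpi[g]$ and $\uth[g]$ by
\[ \nabla_LL=\kappa[g]L,\qquad \nabla_AL=\chi_A^B\partial_B+\varpi_A[g]L,\qquad \uth[g]=-\bar g^{AB}g(\nabla_A\partial_B,\uL). \]
For $g_0$ these quantities are $0$, $0$ and $-\theta$. The null structure equations (see \cite{CCM} and \cite[section 3.1]{CP}) are
\begin{equation}\label{Null}
\begin{aligned}
\Ric(L,L)&=\theta\kappa[g]-r^{-2}\tr\hat\chi^2,\\
\Ric(L,\partial_A)&=(L+\theta)\varpi_A[g]-\partial_A\kappa[g]+r^{-1}(\mathrm{div}_\gamma\hat\chi)_A,\\
\bar g^{AB}R_{AB}&=(L+\theta+\kappa[g])\uth[g]+r^{-2}\big(\mathrm{Scal}_\gamma-2\,\mathrm{div}_\gamma\varpi[g]-2|\varpi[g]|^2_\gamma\big).
\end{aligned}
\end{equation}
Setting the right-hand sides equal to zero and writing $\vartheta=r(\uth+\theta)$, we obtain the constraints for three unknowns $\kappa,\varpi,\vartheta$:
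\begin{equation}\label{Con}
\begin{aligned}
r\kappa&=\tr\hat\chi^2/(n-1)\ \geq0,\\
(S+n-1)\varpi_A&=\partial_A(r\kappa)-(\mathrm{div}_\gamma\hat\chi)_A,\\
(S+n-2+r\kappa)\vartheta&=(n-1)(n-2+r\kappa)-\mathrm{Scal}_\gamma+2\,\mathrm{div}_\gamma\varpi+2|\varpi|_\gamma^2 .
\end{aligned}
\end{equation}
Given a solution, we define the gauge source on $\cC$ by
\begin{equation}\label{W}
W=\Gamma[g_0]+V,\qquad V(L)=-2\kappa,\quad V(\partial_A)=-2\varpi_A,\quad V(\uL)=-\vartheta/r ,
\end{equation}
and extend it by $W_a(t,x)=\zeta(|y|)W_a(t,tx/r)$.

\begin{proposition}\label{PropW}
Suppose that $\|\gamma\|_T$ is small enough for some $T>0$. Then \eqref{Con} has exactly one solution with $\varpi$ and $\vartheta$ bounded near the vertex, and it is smooth on the whole cone. For $t<T$,
\[ \sum_{|I|\leq N+2}|(t\partial)^I(g_0-\eta)|+\sum_{|I|\leq N+1}|(t\partial)^I(tW)|\lesssim\|\gamma\|_T .\]
If $\gamma_j\to\gamma$ in $C^\infty_{\rm loc}$ with $\|\gamma_j\|_T$ uniformly small, then $W_j\to W$ in $C^{N+1}_{\rm loc}(\{0<t<R\})$.
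\end{proposition}

The proof is in appendix \ref{AppA}. From now on $W$ is the $1$-form associated with this solution.

\subsection{Function spaces}\label{Spaces}

Let $\d\mathrm v=\d t\,\d y/(t\rho)$. For functions on $K_T$ we define
\[ \|f\|^2_{\cH^l}=\sup_{\tau\leq T}\sum_{|I|\leq l}\int_{K_\tau\setminus K_{\tau/2}}|Z^If|^2\,\d\mathrm v,\qquad \|f\|_{\mathcal A^l}=\sum_{|I|\leq l}\sup_{K_T}|Z^If| ,\]
and $\cB^l=\cH^l+\mathcal A^l$ with the norm of a sum of Banach spaces. Near $\cC$, use the coordinates $\log t$, $\log\rho$ and $\omega=x/r$. The fields $Z$ and the coordinate fields are then combinations of one another, with coefficients smooth in $y$ up to $|y|=1$. So $\cH^l$ is an ordinary Sobolev space on a manifold with a cylindrical end, taken uniformly over dyadic time intervals. For $l\geq n+3$ we therefore have, uniformly in $T$:
\begin{itemize}
\item[(P1)] $\cB^l$ is a Banach algebra, $\cH^l$ is an ideal in it, and $\cB^l\subset\mathcal A^{l-n}$.
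\item[(P2)] $\|Z^If\,Z^Jf'\|_{\cH^0}\lesssim\|f\|_{\cB^l}\|f'\|_{\cH^l}$ if $|I|,|J|\leq l$ and $|I|+|J|\leq l+1$.
\item[(P3)] $\cB^l\subset\rho^{-p}\cH^l$ for $p>0$.
\item[(P4)] If $f$ extends continuously by $0$ to $\cC$, then $\|f/\rho\|_{\mathcal X}\lesssim\|t\partial f\|_{\mathcal X}$ for $\mathcal X=\cB^l$ and for $\mathcal X=\rho^p\cH^l$, $p>-1$.
\end{itemize}
The first three properties follow from the Sobolev embedding and \eqref{VF}. For the Hardy inequality (P4), write $f/\rho=\int_0^1(\partial_\rho f)(t,s\rho,\omega)\,\d s$ near $\cC$. The dilation $\rho\mapsto s\rho$ is bounded on $\cB^l$ uniformly in $s\leq1$, and has norm $O(s^p)$ on $\rho^p\cH^l$. Away from $\cC$, use Poincar\'e's inequality.

\begin{definition}
For $\varsigma\in\{\sigma,2\sigma\}$ we put
\[ \|\phi\|_{\varsigma,l}=\|\rho^{\varsigma}t\partial\phi\|_{\cH^l}+\sum_i\|\rho^{\varsigma-1/2}B_i\phi\|_{\cH^l}+\|\rho^{\varsigma-1}\phi\|_{\cH^l}. \]
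The size of a metric $g=g_0+w$ on $K_T$ is
\[ X_T(g)=\|w\|_{2\sigma,N}+\|w^\top\|_{\sigma,N}. \]
\end{definition}

If $X_T(g)$ is finite, (P1) shows that for $|I|\leq N-n$,
\begin{equation}\label{Point}
|Z^Iw|\lesssim X_T(g)\,\rho^{1-2\sigma},\qquad |Z^I(t\partial w)|\lesssim X_T(g)\,\rho^{-2\sigma}.
\end{equation}
Then $g$ belongs to $H^{N+1}_{\rm loc}(K_T)\subset C^{N+1-n}(K_T)$. It is locally H\"older continuous of exponent $1-2\sigma$ up to $\cC$, and $g=g_0$ on $\cC$. In particular $\cC$ is null for $g$ and the induced metric is $r^2\gamma$.

\section{Results}\label{Res}

\subsection{Data that are small at all scales}

\begin{theorem}\label{T1}
There exist $\ve_0,\delta_0>0$ with the following property. Let $0<R\leq\infty$ and let $\gamma$ be a free datum with $\|\gamma\|_R\leq\ve_0$. Then \eqref{Ein} has exactly one solution $g$ on $K_R$ with $X_R(g)\leq\delta_0$. It satisfies
\begin{equation}\label{Main}
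X_T(g)\lesssim\|\gamma\|_T\qquad\text{for all }T\leq R .
\end{equation}
If $\gamma_j\to\gamma$ in $C^\infty_{\rm loc}$ with $\|\gamma_j\|_R\leq\ve_0$, the solutions converge in $C^2_{\rm loc}(K_R)$.
\end{theorem}

By \eqref{Point} and \eqref{Main}, $|g-\eta|\lesssim\|\gamma\|_t$. The solution therefore inherits at the vertex any rate of decay that $\|\gamma\|_t$ may have.

\subsection{Large data}

\begin{theorem}\label{T2}
There exists $\ve_1\in(0,\ve_0]$ with the following property. Let $\gamma$ be a free datum on $(0,R)$ with $\|\gamma\|_{t_1}\leq\ve_1$ for some $t_1\in(0,R)$. For every $T_1\in(t_1,R)$ there is $q_0>0$ such that the solution on $K_{t_1}$ extends to a solution of \eqref{Ein} on
\[ K_{t_1}\cup\big(K_{T_1}\cap\{q<q_0\}\big). \]
The extension is in $H^{N+1}_{\rm loc}$ and satisfies \eqref{Point} with finite constants. In particular it takes the prescribed data on all of $\cC\cap\{t<T_1\}$.
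\end{theorem}

\begin{corollary}\label{Cor}
Let $\gamma$ be smooth on the blown-up cone $[0,R)\times S^{n-1}$, with $\gamma(0)=\mathring\gamma$. Then the conclusion of theorem \ref{T2} holds for some $t_1>0$, and $g=\eta+O(t)$ at the vertex. When $n=3$, every smooth family of conformal structures on $[0,R)\times S^2$ is of this form after a diffeomorphism of $S^2$.
\end{corollary}

Indeed $\|\gamma\|_T=O(T)$ for such data, and the last assertion is the uniformization theorem.

\subsection{Infinite cones and self-similar solutions}

\begin{theorem}\label{T3}
Let $R=\infty$ and let $g$ be the solution of theorem \ref{T1}, with $\ve_0$ small enough.
\begin{enumerate}
\item Every future-directed causal geodesic of $(K_\infty,g)$ is future complete.
\item If $g$ is flat, then $\gamma$ does not depend on $r$.
\item If $\gamma(\Lambda r)=\gamma(r)$ for some $\Lambda>1$, then $g_{ab}(\Lambda t,\Lambda x)=g_{ab}(t,x)$, so the dilation by $\Lambda$ is a homothety. If moreover $\gamma$ is not constant, the curvature in an orthonormal frame adapted to the slices $t=\mathrm{const}$ blows up like $t^{-2}$ along a sequence of points tending to the vertex.
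\end{enumerate}
\end{theorem}

\begin{remark}
Limited regularity across the cone already occurs for $\Box_\eta\phi=0$ when $n=3$. The solution that is homogeneous of degree zero and equals $x^1/r$ on $\cC$ is
\[ \phi=\frac{x^1}{r}\Big(\frac1{|y|}-\frac{\rho}{|y|^2}\,\mathrm{artanh}\,|y|\Big). \]
It contains a term $\rho\log\rho$, so it is H\"older continuous of every exponent less than $1$ but not Lipschitz. Our solutions can be given any such exponent, and any finite interior regularity, by the choice of $\sigma$ and $N$.
\end{remark}

\begin{remark}
Uniqueness is asserted in the gauge \eqref{W}; we do not prove uniqueness up to isometry among all developments of low regularity. For the special data treated in \cite{Ch} and \cite{SR}, those papers obtain more regularity at the cone than we do. In particular we do not claim that the time reverses of our self-similar solutions are naked singularities in the sense of \cite{SR}.
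\end{remark}

\section{Proofs of the main results}\label{Pro}

For a metric $g=g_0+w$ we use throughout the notations
\[ h=g^{-1}-\eta^{-1},\quad \ell=g^{-1}k,\quad \alpha=h(k,k)/\rho,\quad \lambda=g^{-1}(k,k)=-\rho(1-\alpha),\quad P=Dg .\]
We write $Bf$ for the collection of the $B_if$.

\subsection{The energy estimate}

By \eqref{VF}, the only term of $t^2h^{ab}\partial_a\partial_b$ that contains two transverse derivatives is $h(k,k)D^2=\alpha(S-y^iB_i)D$. Hence
\begin{equation}\label{Princ}
\cP=t^2\Box_\eta+\sum_{|J|\leq1}\mathsf A_J^c\,Z^J\,(t\partial_c),
\end{equation}
where the $\mathsf A^c_J$ are linear in $(h,\alpha)$ with coefficients smooth in $y$.

\begin{lemma}\label{Energy}
Let $l\in\{N-1,N\}$ and $\varsigma\in\{\sigma,2\sigma\}$. There is $\delta_*>0$ such that, if
\begin{equation}\label{Hyp}
\|h\|_{\cB^l}+\|\alpha\|_{\cB^l}+\sup_{K_T}\rho^{1/4}|t\partial h|\leq\delta_* ,
\end{equation}
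then every $\phi\in H^{l+2}_{\rm loc}(K_T)$ with $\|\phi\|_{\varsigma,l}<\infty$ satisfies $\|\phi\|_{\varsigma,l}\lesssim\|\rho^\varsigma\cP\phi\|_{\cH^l}$.
\end{lemma}

{\bf Proof.} \emph{Step 1: the basic estimate.} Consider the current
\[ J^a=\tfrac12\delta^a_0\,g^{bc}\partial_b\phi\,\partial_c\phi-g^{ab}\partial_b\phi\,\phi_t ,\qquad\phi_t=\partial_t\phi .\]
Direct calculation gives
\begin{gather}
J(\d t)=\tfrac12\big(-g^{00}\phi_t^2+g^{ij}\partial_i\phi\,\partial_j\phi\big),\qquad J(k)=\tfrac12\big(-\lambda\phi_t^2+g^{ij}e_i\phi\,e_j\phi\big),\label{Jk}\\
\partial_aJ^a=-t^{-2}\phi_t\cP\phi+\tfrac12\partial_th^{bc}\partial_b\phi\,\partial_c\phi-\partial_ah^{ab}\partial_b\phi\,\phi_t .\nonumber
\end{gather}
In the last two terms, decompose each derivative by \eqref{VF}. The terms with only transverse derivatives have the coefficient $(\partial_th)(k,k)$. This is $O(\delta_*/t)$, because $D(\rho\alpha)=(S-y^iB_i)\alpha+\alpha D\rho$. Also $|Bh|\lesssim\delta_*$. Therefore
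\begin{equation}\label{Div}
|\partial_aJ^a|\leq t^{-2}|\phi_t\cP\phi|+C\delta_*t^{-1}\big(|\partial\phi|^2+\rho^{-1/4}|\bar\partial\phi||\partial\phi|\big).
\end{equation}
We use the weight $\psi=\rho^{-\mu}t^{-\nu}$ with $\mu=1-2\varsigma$ and $\nu=1-\sigma$. Note that $\mu\geq1/2$ and $\nu-\mu\geq\sigma$. Since $\d\rho=2(k-\rho\,\d t)/t$,
\[ -\d\psi=\frac\psi t\Big[\frac\mu\rho(2k-\rho\,\d t)+(\nu-\mu)\,\d t\Big]. \]
When $h=0$, we have $J(\d t)=\frac12|\partial\phi|^2$ and
\[ J(2k-\rho\,\d t)=\tfrac12(\rho\phi_t+y\cdot\bar\partial\phi)^2+(1-\tfrac\rho2)|\bar\partial\phi|^2-\tfrac12(y\cdot\bar\partial\phi)^2\geq\tfrac12|\bar\partial\phi|^2 .\]
By \eqref{Jk}, the presence of $h$ changes $J(k)$ by $O(\delta_*)(\rho\phi_t^2+|\bar\partial\phi|^2)$ and $J(\d t)$ by $O(\delta_*)|\partial\phi|^2$. So for $\delta_*$ small,
\begin{equation}\label{Bulk}
-J(\d\psi)\gtrsim\psi t^{-1}\big(|\partial\phi|^2+\rho^{-1}|\bar\partial\phi|^2\big).
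\end{equation}
We have $\psi t^{-1}|\partial\phi|^2\d t\,\d x=t^c\rho^{2\varsigma}|t\partial\phi|^2\d\mathrm v$, where $c=n-2-\nu\geq\sigma$. As $c>0$, the right-hand side of \eqref{Bulk} is integrable on $K_\tau$, by summation over dyadic intervals.

Now integrate $\partial_a(\psi J^a)$ over $\{\tau_0<t<\tau,\ \rho>\rho_0\}$. The flux through $t=\tau$ is non-negative. The flux through $\rho=\rho_0$ is integrable with respect to $\d\rho_0/\rho_0$, by \eqref{Jk} and the integrability just noted. The flux through $t=\tau_0$ is likewise integrable with respect to $\d\tau_0/\tau_0$. Both therefore tend to zero along suitable sequences. Using \eqref{Div}, \eqref{Bulk} and the Cauchy-Schwarz inequality,
\[ \int_{K_\tau}t^c\rho^{2\varsigma}\big(|t\partial\phi|^2+\rho^{-1}|B\phi|^2\big)\d\mathrm v\lesssim\int_{K_\tau}t^c\rho^{2\varsigma}|\cP\phi|^2\d\mathrm v\lesssim\tau^c\|\rho^\varsigma\cP\phi\|^2_{\cH^0}. \]
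Restricting the left-hand side to $t>\tau/2$ and taking the supremum over $\tau$, we get
\begin{equation}\label{Basic}
\|\rho^\varsigma t\partial\phi\|_{\cH^0}+\|\rho^{\varsigma-1/2}B\phi\|_{\cH^0}\lesssim\|\rho^\varsigma\cP\phi\|_{\cH^0}.
\end{equation}

\emph{Step 2: commutation.} We have $\Box_\eta B_i=B_i\Box_\eta$ and $\Box_\eta S=(S+2)\Box_\eta$. The commutators $[Z,Z']$ are combinations of the $Z$, and the $[Z,t\partial_a]$ are combinations of the $t\partial_b$, with coefficients smooth in $y$. It follows from \eqref{Princ} that for $|I|\leq l$, $\cP Z^I\phi$ is a combination, with such coefficients, of terms
\[ Z^{I'}\cP\phi\quad(|I'|\leq l),\qquad Z^{I_1}\mathsf A\cdot Z^{I_2}(t\partial\phi)\quad(|I_1|,|I_2|\leq l,\ |I_1|+|I_2|\leq l+1). \]
By (P2),
\begin{equation}\label{Comm}
\|\rho^\varsigma\cP Z^I\phi\|_{\cH^0}\lesssim\|\rho^\varsigma\cP\phi\|_{\cH^l}+\|\mathsf A\|_{\cB^l}\|\rho^\varsigma t\partial\phi\|_{\cH^l}.
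\end{equation}
Apply \eqref{Basic} to each $Z^I\phi$ and absorb the last term of \eqref{Comm}. By \eqref{VF}, $Z^IB_i\phi$ is a combination of the $B_jZ^{I'}\phi$ with $|I'|\leq|I|$, so this bounds the first two terms of $\|\phi\|_{\varsigma,l}$. The third is bounded by (P4). \qed

\subsection{Structure of the equations}

We write $\cB=\cB^N$ and $\cH_p=\rho^p\cH^N$. Then
\[ \cH_p\cH_{p'}\subset\cH_{p+p'},\qquad\cB\,\cH_p\subset\cH_p,\qquad\cH_0\subset\cB\subset\cH_{-\sigma}. \]
The notation $f\in\mathcal X(\delta)$ means $\|f\|_{\mathcal X}\lesssim\delta$.

\begin{proposition}\label{Struct}
Let $g$ solve \eqref{Ein} on $K_T$. Put $\ve=\|\gamma\|_T$ and $\delta=\ve+X_T(g)$. If $\delta$ is small enough, the left-hand side of \eqref{Hyp} is $O(\delta)$, and
\begin{equation}\label{Source}
\|\cP w\|_{\cH_{-2\sigma}}\lesssim\ve+\delta^2,\qquad\|\cP(w^\top)\|_{\cH_{-\sigma}}\lesssim\ve+\delta^2+\|w\|_{2\sigma,N}.
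\end{equation}
\end{proposition}

{\bf Proof.} \emph{Step 1: the metric.} Since $\sigma\leq1/8$, the definition of $X_T$ gives
\[ w\in\cH_{1-2\sigma}(\delta),\qquad Bw\in\cH_{1/2-2\sigma}(\delta)\subset\cH_{2\sigma}(\delta). \]
Using proposition \ref{PropW} and the Neumann series for $g^{-1}$, we obtain
\begin{equation}\label{S1}
g-\eta,\ h,\ Bg,\ Bh\in\cB(\delta),\qquad P,\ t\partial h\in\cH_{-2\sigma}(\delta),\qquad P^\top\in\cH_{-\sigma}(\delta).
\end{equation}
For the last assertion, note that $(Dw)^\top-D(w^\top)$ is linear in $w$. By \eqref{g0k}, $h(k,\cdot)=\ell+S/t=g^{-1}w(S/t)$. Hence
\begin{equation}\label{S2}
h(k,\cdot)\in\cH_{1-2\sigma}(\delta),\qquad B\big(h(k,\cdot)\big)\in\cH_{2\sigma}(\delta).
\end{equation}
Differentiating the inverse matrix, we deduce
\begin{equation}\label{S3}
(B_jg)(\ell,\ell)=-(B_jh)(k,k)=-B_j\big(h(k,k)\big)+2h(k,B_jk)\in\cH_{2\sigma}(\delta).
\end{equation}

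\emph{Step 2: the gauge condition.} Put
\[ z=P(\ell,\cdot)-\tfrac12(\mathrm{tr}_gP)\,k .\]
By \eqref{VF}, $t\Gamma[g]-z$ is linear in $Bg$, with coefficients linear in $g^{-1}$. The gauge condition $\Gamma[g]=W$ therefore gives
\begin{equation}\label{S4}
z\in\cB(\delta).
\end{equation}
By \eqref{S2}, $\lambda=-\rho+h(k,k)\in\cH_{2\sigma}(1)$. Consequently
\begin{equation}\label{S5}
\begin{gathered}
P(\ell,\ell)=z(\ell)+\tfrac12\lambda\,\mathrm{tr}_gP\in\cB(\delta),\\
D\big(h(k,k)\big)=-P(\ell,\ell)+2h(k,Dk)\in\cB(\delta).
\end{gathered}
\end{equation}
So $t\partial(h(k,k))\in\cB(\delta)$, and $h(k,k)$ vanishes on $\cC$. By (P4), $\alpha\in\cB(\delta)$. This proves the assertion on \eqref{Hyp}, and shows that $\lambda\in\rho\cB(1)$ and $\lambda\leq-\rho/2$.

\emph{Step 3: the right-hand side of \eqref{Red}.} Decompose $P$ as in \eqref{Split}. By lemma \ref{Alg}, $Q$ and $Q^\top$ are sums of terms of the following types, with coefficients polynomial in $y$ and $g^{-1}$:
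\begin{align*}
Q&:\quad\lambda PP,\quad zz,\quad zP,\quad P^\top P^\top,\quad P\,Bg,\quad Bg\,Bg\,;\\
Q^\top&:\quad\lambda PP,\quad zz,\quad P^\top Bg,\quad P\cdot(Bg)(\ell,\ell),\quad Bg\,Bg .
\end{align*}
By \eqref{S1}, \eqref{S3} and \eqref{S4}, the terms of the first line are in $\cH_{-2\sigma}(\delta^2)$ and those of the second line are in $\cH_{-\sigma}(\delta^2)$. Next,
\[ t^2\nabla_{(a}W_{b)}=t^2\partial_{(a}W_{b)}-t\Gamma_{cab}\,g^{cd}\,tW_d . \]
The part of $t\Gamma_{cab}$ that involves $P$ is $\frac12(k_aP_{cb}+k_bP_{ca}-k_cP_{ab})$. Its tangential part in $a,b$ is $-\frac12k_cP^\top_{ab}$. So $t^2\nabla_{(a}W_{b)}$ is in $\cH_{-2\sigma}(\ve)$ and its tangential part is in $\cH_{-\sigma}(\ve)$. Finally $\cP g_0\in\cB(\ve)$. We have shown that
\[ \cP w\in\cH_{-2\sigma}(\ve+\delta^2),\qquad(\cP w)^\top\in\cH_{-\sigma}(\ve+\delta^2). \]

\emph{Step 4: commuting with the projection.} If $c$ is a smooth function of $y$, then
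\[ \cP(cw)-c\,\cP w=2(t\ell c)\,Dw+2g^{ai}(t\partial_ac)B_iw+w\,\cP c .\]
Since $Sc=0$, we have $t\ell c=h(k,t\,\d c)\in\cH_{1-2\sigma}(\delta)$. The right-hand side is thus in $\cH_0(\|w\|_{2\sigma,N})$. Taking $c=e_i^ae_j^b$ gives the second estimate in \eqref{Source}. \qed

\medskip
We record the boundary value of $P(\ell,\ell)$. On a compact interval of $t$, \eqref{Point} gives
\[ W-\Gamma[g_0]=\Gamma[g]-\Gamma[g_0]=(\partial_tw)(\ell,\cdot)-\tfrac12(\mathrm{tr}_g\partial_tw)k+O(\rho^{1-2\sigma}). \]
Contract with $\ell=-S/t+O(\rho^{1-2\sigma})$, and use \eqref{W}, $\lambda=O(\rho)$ and $(\partial_tg_0)(S,\cdot)=0$. With $\kappa=\kappa(t,\omega)$, we find
\begin{equation}\label{Kappa}
(\partial_tw)(\ell,\ell)=2\kappa+O(\rho^{1-2\sigma}),\qquad P(\ell,\ell)=2t\kappa+O(\rho^{1-2\sigma}).
\end{equation}

\subsection{Proof of Theorem \ref{T1}}

\emph{Data that are round near the vertex.} Suppose first that $\gamma=\mathring\gamma$ for small $r$, and fix $T_1<R$. Let $g$ be the local smooth solution of the Cauchy problem \eqref{Cauchy} of proposition \ref{Smooth}. As long as it exists, it solves \eqref{Ein} inside the cone and equals $g_0$ on $\cC$. The quantity $X_T(g)$ is finite, continuous in $T$, and zero for small $T$. While it is small, lemma \ref{Energy} with $l=N$ and proposition \ref{Struct} give
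\[ \|w\|_{2\sigma,N}\lesssim\ve+\delta^2,\qquad\|w^\top\|_{\sigma,N}\lesssim\ve+\delta^2+\|w\|_{2\sigma,N}. \]
Hence $X_T\leq C(\|\gamma\|_T+X_T^2)$. If $\|\gamma\|_R$ is small, continuity yields $X_T\leq2C\|\gamma\|_T$ throughout the interval of existence.

In particular $g$ stays close to $\eta$ inside the cone, and $\d q$ is timelike there because $\lambda\leq-\rho/2$. By proposition \ref{Smooth}, $g$ is bounded in $C^2$ and uniformly hyperbolic on $\{q\leq q_1\}$ for some $q_1>0$. On $\{q\geq q_1\}$ it is bounded in $C^2$ by \eqref{Point}. The solution therefore continues up to $T_1$ and satisfies \eqref{Main}.

\emph{General data.} Let $0\leq\zeta_1\leq1$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\gamma_j$ be the metric conformal to $\mathring\gamma+\zeta_1(jr)(\gamma-\mathring\gamma)$ that has the volume form of $\mathring\gamma$. By scale invariance, $\|\gamma_j\|_T\lesssim\|\gamma\|_T$ uniformly in $j$. Let $g_j$ be the corresponding solution on $K_{T_j}$, where $T_j\uparrow R$. The $g_j$ satisfy \eqref{Main} uniformly, so they are bounded in $H^{N+1}_{\rm loc}(K_R)$. A subsequence converges weakly in that space and strongly in $C^2_{\rm loc}$. Since $W_j\to W$, the limit solves \eqref{Ein}. It satisfies \eqref{Main} by lower semicontinuity of the norms.

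\emph{Uniqueness.} Let $g,g'$ be two solutions with $X_R\leq\delta_0$, and put $\delta=\ve_0+\delta_0$. We denote by $\Delta f$ the difference between the values of a quantity $f$ for $g$ and for $g'$. In this paragraph all spaces are taken with $N-1$ derivatives. Put
\[ d=\|\Delta g\|_{2\sigma,N-1}+\|\Delta g^\top\|_{\sigma,N-1}<\infty .\]
The formulae in steps 1 and 2 of proposition \ref{Struct} give
\begin{gather*}
\Delta h,\ \Delta\lambda\in\cH_{1-2\sigma}(d),\qquad\Delta Bg,\ \Delta Bh,\ \Delta z,\ \Delta\big((Bg)(\ell,\ell)\big)\in\cH_{2\sigma}(d),\\
\Delta P\in\cH_{-2\sigma}(d),\qquad\Delta P^\top\in\cH_{-\sigma}(d).
\end{gather*}
In particular $\Delta(\lambda\,\mathrm{tr}_gP)\in\cH_{1-4\sigma}(d)\subset\cH_{2\sigma}(d)$. Then \eqref{S5} and (P4) give $\Delta\alpha\in\cH_{2\sigma}(d)$, and so $\Delta\mathsf A\in\cH_{2\sigma}(d)$. Now, with $\cP$ the operator of $g$,
\[ \cP\Delta g=\Delta\big(2Q+2t^2\nabla_{(a}W_{b)}\big)-\sum_{|J|\leq1}\Delta\mathsf A^c_J\,Z^J(t\partial_cg'). \]
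The sum is in $\cH_0(\delta d)$. In the first term, $t^2\partial W$ cancels, and every other monomial listed in step 3 has two factors of size $\delta$. This term is therefore in $\cH_{-2\sigma}(\delta d)$, and its tangential part is in $\cH_{-\sigma}(\delta d)$. Step 4 applies to $\Delta g$, and lemma \ref{Energy} applies with $l=N-1$. We obtain
\[ \|\Delta g\|_{2\sigma,N-1}\lesssim\delta d,\qquad\|\Delta g^\top\|_{\sigma,N-1}\lesssim\delta d+\|\Delta g\|_{2\sigma,N-1}. \]
So $d=0$ if $\delta$ is small. We choose $\delta_0$ accordingly, and then $\ve_0$ so small that \eqref{Main} implies $X_R\leq\delta_0$.

Continuous dependence follows from uniqueness and the compactness argument above. \qed

\subsection{Proof of Theorem \ref{T2}}

We use the same approximations $\gamma_j$. We choose $\ve_1$ so that the preceding construction works on $K_{t_1}$ with $\sigma/2$ in place of $\sigma$. This gives smooth solutions $g_j$ for $t<t_1$. It suffices to continue them to $\{t<T_1,\ q<q_0\}$ with bounds, and with $q_0$, independent of $j$. The compactness argument then concludes the proof, and the limit agrees on $K_{t_1}$ with the solution of theorem \ref{T1} by uniqueness.

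We drop the index $j$. Constants may now depend on $\gamma$, $t_1$ and $T_1$, but not on $j$, $q_0$ or $T$. For $t_1\leq T\leq T_1$ and small $q_0$, we compute all norms on
\[ \mathcal D_T=\{t_1/2<t<T,\ 0<q<q_0\}. \]
In the variables $(\log t,\log q,\omega)$ this is the product of an interval, a half-line and the sphere. So (P1)--(P4) hold uniformly, and (P3) improves to $\|f\|_{\cH_{-p}}\lesssim q_0^p\|f\|_\cB$. The bound with exponent $\sigma/2$ on $K_{t_1}$ gives
\begin{equation}\label{Start}
X_{t_1}\lesssim q_0^{\sigma/2}.
\end{equation}
Assume that the solution of \eqref{Cauchy} exists on $\{t<T,\ q<q_0\}$, with $q=q_0$ spacelike and $X_T\leq1$. We improve both assumptions.

Since $\|w\|_\cB\lesssim q_0^{1-2\sigma}$, the metric $g$ is close to $g_0$ and its inverse is bounded in $\cB$. Steps 1 and 2 of proposition \ref{Struct} then hold with $\delta$ replaced by a constant. So the left-hand side of \eqref{Hyp} is bounded, and \eqref{Kappa} holds uniformly. At fixed $t$ and $\omega$ we have $2\partial_\rho=D-|y|^{-2}y^iB_i$. By \eqref{Point}, \eqref{S5} and \eqref{Kappa},
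\[ \partial_\rho\big(h(k,k)\big)=-t\kappa+O(\rho^{1-2\sigma}). \]
Because $\kappa\geq0$, it follows that $\lambda\leq-\rho/2$ for $q_0$ small. The level sets of $q$ are therefore spacelike, and $J(k)\gtrsim|\bar\partial\phi|^2$ by \eqref{Jk}.

Writing $P=Dg_0+Dw$, we have $\|P\|_{\cH_{-2\sigma}}+\|P^\top\|_{\cH_{-\sigma}}\lesssim q_0^\sigma+X_T$. Each term in steps 3 and 4 of proposition \ref{Struct} either is bounded in $\cB$ or contains a factor $P$, $P^\top$ or $Dw$. Hence
\[ \|\cP w\|_{\cH_{-2\sigma}}+\|\cP(w^\top)\|_{\cH_{-\sigma}}\lesssim q_0^\sigma+X_T .\]
Put
\[ \mathsf e(\tau)=\sum_{|I|\leq N}\int_{\{t=\tau,\,0<q<q_0\}}\big(\rho^{4\sigma}|t\partial Z^Iw|^2+\rho^{2\sigma}|t\partial Z^Iw^\top|^2\big)\frac{\d y}\rho,\qquad Y_T^2=\int_{t_1/2}^T\mathsf e(\tau)\,\d\tau .\]
Choose $\tau_0\in(t_1/2,t_1)$ with $\mathsf e(\tau_0)\lesssim X_{t_1}^2$. We repeat the proof of lemma \ref{Energy} on $\mathcal D_T\cap\{t>\tau_0\}$, now keeping the flux through $t=T$. The flux through $q=q_0$ is non-negative. In place of \eqref{Bulk} we have
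\[ -J(\d\psi)\geq\psi t^{-1}\big(C^{-1}\rho^{-1}|\bar\partial\phi|^2-C|\partial\phi|^2\big). \]
The estimates \eqref{Div} and \eqref{Comm} hold with bounded constants, and the mixed term in \eqref{Div} is absorbed by Young's inequality. Summing over $\phi=Z^Iw$ and $\phi=Z^Iw^\top$ and using (P4), we obtain
\[ \mathsf e(T)+X_T^2\lesssim X_{t_1}^2+(q_0^\sigma+X_T)Y_T+Y_T^2 .\]
By \eqref{Start} and Young's inequality, $\mathsf e(T)+X_T^2\lesssim q_0^\sigma+Y_T^2$. Gronwall's lemma now gives $X_T^2\lesssim q_0^\sigma$, which improves $X_T\leq1$ if $q_0$ is small.

As before, proposition \ref{Smooth} and \eqref{Point} bound $g$ in $C^2$. The solution therefore continues up to $T_1$. \qed

\subsection{Proof of Theorem \ref{T3}}

\emph{Completeness.} Consider a future-directed causal geodesic. Let a dot denote the derivative in an affine parameter, and let $U=\partial_t+(\d x^i/\d t)\partial_i$ be its velocity, which is bounded. Put $\beta=k(U)$ and $\ell'=\ell/\ell^0$, where $\ell^0=-1+O(\ve_0)$. The vector $\ell'$ is future timelike, so $\beta>0$ and $q$ increases along the geodesic. The vector $U-\ell'$ is tangent to the slices, and $U,\ell'$ are both causal. Therefore
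\[ |U-\ell'|^2\lesssim g(U-\ell',U-\ell')\leq-2g(U,\ell')\lesssim\beta .\]
We have $t\Gamma_{cab}U^aU^b=\beta P_{cb}U^b-\frac12k_cP(U,U)+O(|Bg|)$. From $|P|\lesssim\ve_0\rho^{-1/4}$ and $|P(\ell,\ell)|+|Bg|\lesssim\ve_0$, the geodesic equation gives
\[ \Big|t\frac{\d}{\d t}\log\dot t\,\Big|\lesssim\ve_0\big(1+\rho^{-1/4}\beta^{1/2}\big)\lesssim\ve_0\big(1+\rho^{-1/2}\beta\big). \]
Since $t\,\d\rho/\d t=2(\beta-\rho)$, we have $\rho^{-1/2}\beta=\rho^{1/2}+t\frac{\d}{\d t}\rho^{1/2}$. Integrating, we find $\dot t\leq C't^{C\ve_0}$ to the future of the initial point, where $C'$ depends on the geodesic. On bounded intervals of $t$ the geodesic remains in a compact subset of $K_\infty$, so it exists for all $t$. Its affine length $\int\d t/\dot t$ is infinite when $C\ve_0\leq1$.

\emph{Flatness.} We compute the limit on $\cC$ of one curvature component. Let $\Omega$ be a rotation field of $\R^n$. It commutes with $S$, so
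\begin{align*}
g(R(\Omega,S)S,\Omega)={}&\Omega S\,g(S,\Omega)-\tfrac12\Omega\Omega\,g(S,S)-\tfrac12SS\,g(\Omega,\Omega)\\
&+g(\nabla_S\Omega,\nabla_S\Omega)-g(\nabla_SS,\nabla_\Omega\Omega).
\end{align*}
By \eqref{Point}, as $\rho\to0$ at fixed $t$, the first three terms tend to their values for $g_0$. Let $\nabla^0$ be the connection of $g_0$. For $U,U'\in\{S,\Omega\}$,
\[ \nabla_UU'=\nabla^0_UU'-\tfrac12(\partial_tw)(U,U')\,\ell+O(\rho^{1-2\sigma}). \]
The quantities $g(\ell,\ell)$, $k(\nabla^0_SS)$ and $k(\nabla^0_S\Omega)$ are $O(\rho)$, while $\partial_tw=O(\rho^{-2\sigma})$. The only contribution of $w$ that survives in the limit is therefore $\frac12(\partial_tw)(S,S)\,k(\nabla^0_\Omega\Omega)$. By \eqref{Kappa}, it tends to $r^2\kappa\,\bar g(\chi\Omega,\Omega)$. The field $L$ is geodesic for $g_0$, so the Riccati equation for $g_0$ gives
\[ \lim_{\rho\to0}g(R(\Omega,S)S,\Omega)=-r^2\,\bar g\big((L\chi+\chi^2-\kappa\chi)\Omega,\Omega\big). \]
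If $g$ is flat, this vanishes for all $\Omega$. Thus $L\chi+\chi^2=\kappa\chi$, that is
\[ (S+1)\hat\chi=-\hat\chi^2+r\kappa(1+\hat\chi)=O(|\hat\chi|^2). \]
As $\hat\chi$ is bounded, integration from the vertex yields $\sup|\hat\chi|\lesssim\sup|\hat\chi|^2$. As it is small, $\hat\chi=0$.

\emph{Self-similarity.} If $\gamma(\Lambda r)=\gamma(r)$, the components of $g_0$ are invariant under the dilation by $\Lambda$. So are those of $tW$, by the uniqueness in proposition \ref{PropW}. Then $g_{ab}(\Lambda t,\Lambda x)$ is a solution of \eqref{Ein} with the same value of $X_\infty$, and it equals $g$ by theorem \ref{T1}. If $\gamma$ is not constant, the curvature is non-zero at some point $p\in K_\infty$. Its components at $\Lambda^{-j}p$ are $\Lambda^{2j}$ times those at $p$. \qed

\appendix

\section{Solving the constraint equations on the cone}\label{AppA}

\subsection{Proof of Proposition \ref{PropW}}

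The last two equations of \eqref{Con} are solved in turn. Each has the form $(S+c+b)f=F$, with $c\in\{n-1,n-2\}$ and $b\in\{0,r\kappa\}$. Since $c\geq1$ and $b\geq0$, non-zero homogeneous solutions are unbounded at the vertex. The only bounded solution is
\[ f(r,\omega)=\int_0^r\Big(\frac sr\Big)^c\exp\Big(-\int_s^rb(s',\omega)\frac{\d s'}{s'}\Big)F(s,\omega)\frac{\d s}s .\]
Angular derivatives of the exponential produce only powers of $\log(r/s)$, and these are integrable against $(s/r)^c\,\d s/s$. Derivatives along $S$ are read off from the equation.

The quantities $r\kappa$, $\varpi$ and $\vartheta$ involve one, two and three derivatives of $\gamma$ respectively, and the right-hand sides of \eqref{Con} vanish for $\gamma=\mathring\gamma$. So $N+1$ derivatives of these quantities, along $S$ and along the sphere, are $O(\|\gamma\|_T)$ for $r<T$. The same is true of $t\Gamma[g_0]$. This gives the stated bounds, and the convergence of $W_j$ follows by dominated convergence.

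Only finitely many derivatives of $\gamma$ are assumed bounded near the vertex. The formula thus gives $\varpi$ and $\vartheta$ as many angular derivatives as we have just counted, and all of them when $\gamma$ is round near the vertex or has all its scale-invariant derivatives bounded there. The word ``smooth'' in proposition \ref{PropW} is to be understood in this sense: in general $W$ is of class $C^{N+1}$. We use $W\in C^\infty$ only for data that are round near the vertex. \qed

\subsection{The gauge condition on the cone}

In the rest of this appendix, $\gamma=\mathring\gamma$ for small $r$. Then $W$ is $C^\infty$, and $g_0=\eta$, $W=0$ for small $t$.

\begin{lemma}\label{Gauge}
Let $g$ be smooth up to $\cC\cap\{t<T\}$ and equal to $\eta$ for small $t$. If $g=g_0$ and $\cE(g)=0$ on $\cC$, then $\Upsilon=0$ on $\cC$.
\end{lemma}

{\bf Proof.} Put $M=\partial_t(g-g_0)$. On $\cC$ we have $\ell=-L$ and
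\[ \Gamma_{cab}[g]-\Gamma_{cab}[g_0]=\tfrac12(k_aM_{cb}+k_bM_{ca}-k_cM_{ab}). \]
It follows that
\[ \kappa[g]=\tfrac12M(L,L),\qquad\varpi_A[g]=\tfrac12M(L,\partial_A),\qquad\uth[g]+\theta=\bar g^{AB}M_{AB}, \]
and that $\Gamma[g]-\Gamma[g_0]=-M(L,\cdot)-\frac12(\mathrm{tr}_gM)k$. Since $\mathrm{tr}_gM=-M(L,\uL)+\bar g^{AB}M_{AB}$ and $k(\uL)=2$, comparison with \eqref{W} gives
\[ \Upsilon_L=-2(\kappa[g]-\kappa),\qquad\Upsilon_A=-2(\varpi_A[g]-\varpi_A),\qquad\Upsilon_{\uL}=-(\uth[g]-\uth). \]
We insert $R_{ab}=\nabla_{(a}\Upsilon_{b)}$ in \eqref{Null} and subtract \eqref{Con}. The first equation becomes
\[ -\tfrac12\theta\Upsilon_L=L\Upsilon_L-\kappa[g]\Upsilon_L .\]
As $\Upsilon$ vanishes for small $r$, we get $\Upsilon_L=0$. The second equation then becomes
\[ -\tfrac12(L+\theta)\Upsilon_A=\tfrac12L\Upsilon_A-\chi_A^B\Upsilon_B ,\]
so $\Upsilon_A=0$. The third becomes $-(L+\theta+\kappa)\Upsilon_{\uL}=-\frac12\theta\Upsilon_{\uL}$, so $\Upsilon_{\uL}=0$. \qed

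\subsection{Reduction to a Cauchy problem}

\begin{proposition}\label{Smooth}
Let $T_1<R$. There is a smooth tensor $f^-$ on $\{0<t\leq T_1\}$, supported in $\{t\leq r\leq2t\}$ and zero for small $t$, with the following property. Let $g$ be a smooth solution of
\begin{equation}\label{Cauchy}
\cE(g)=f^-,\qquad g=\eta\ \text{ for small }t ,
\end{equation}
on $\{0<t<T,\ q<q_0\}$, where $T\leq T_1$ and $0<q_0\leq\infty$. Assume that the slices and the boundary $q=q_0$ are spacelike. Then $g=g_0$ on $\cC$, and $g$ solves \eqref{Ein} inside the cone.

If moreover $\d q$ is timelike inside the cone, then $g$ coincides on $\{q\leq q_1\}$ with a metric $\tilde g$ that is smooth on $\{0<t\leq T_1\}$ and has spacelike slices. Here $\tilde g$ and $q_1>0$ do not depend on $T$.
\end{proposition}

{\bf Proof.} We first determine the Taylor series of the solution along $\cC$. When $g=g_0$ on $\cC$, we have there $\lambda=0$, $t\ell=-S$ and $Bg=Bg_0$. Equation \eqref{Red} restricted to $\cC$ then takes the form
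\begin{equation}\label{ODE}
-2SP+c\,P+F=2Q+2t^2\nabla_{(a}W_{b)} ,
\end{equation}
where the scalar $c$ and the tensor $F$ are known. This is a system of ordinary differential equations for $P$ along the generators, which we solve with $P=0$ for small $r$.

Although \eqref{ODE} is quadratic, its solution cannot blow up. Suppose that it exists for $r<r^*$. Lemma \ref{Gauge}, applied to any metric with this $1$-jet, shows that $z$ is a known smooth $1$-form. By the identity in \eqref{S3}, $(Bg)(\ell,\ell)=0$ on $\cC$, and the $e_i$ are constant along the generators. Lemma \ref{Alg} then shows that the tangential part of \eqref{ODE} is a linear system for $P^\top$ alone, so $P^\top$ is bounded. Once $z$ and $P^\top$ are known, the same lemma shows that \eqref{ODE} is linear in $P$. So $P$ is bounded and the solution continues past $r^*$.

For $j\geq1$, the equation $\partial_t^j\cE(g)=0$ on $\cC$ is a linear system along the generators for $\partial_t^{j+1}g$, with coefficients depending on lower derivatives. We solve these systems in turn, with zero data for small $r$. Borel's lemma provides a smooth metric $g_1$ on $\{0<t\leq T_1\}$ with this Taylor series. We may take it uniformly close to $g_0$, and equal to $\eta$ for small $t$ and for $r\geq2t$. The tensor $f=\cE(g_1)$ vanishes to infinite order on $\cC$. We let $f^-=f$ for $r\geq t$ and $f^-=0$ for $r<t$.

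The cone is null for $g_1$, so uniqueness gives $g=g_1$ on $\{r\geq t\}$. Thus $g=g_0$ on $\cC$ and $\cE(g)=0$ inside the cone. By lemma \ref{Gauge}, $\Upsilon$ vanishes on $\cC$, and so does its energy flux through $\cC$, which involves only tangential derivatives. It also vanishes for small $t$. The energy estimate for \eqref{Bianchi} gives $\Upsilon=0$ inside the cone, and \eqref{Ein} follows.

For the last assertion, put $f_s=f^-+\zeta_1((t-r)/s)f$. Since $f$ is flat on $\cC$, $f_s\to f$ in $C^\infty$ as $s\to0$. By Cauchy stability around $g_1$, for some $s>0$ the equation $\cE(\tilde g)=f_s$ has a smooth solution on $\{0<t\leq T_1\}$ that equals $\eta$ for small $t$. If $q_1<q_0$ is small, then $f_s=f^-$ on $\{q\leq q_1\}$. The boundary of this region is spacelike for $g$, so $g=\tilde g$ there by uniqueness. \qed

\section{The quadratic terms}\label{AppB}

In this appendix, indices are raised and contracted with $g$, and $\langle\cdot,\cdot\rangle$ is the associated bilinear form. We put $\mathfrak b(P,P')=\langle P,P'\rangle-\frac12\mathrm{tr}_gP\,\mathrm{tr}_gP'$.

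\begin{lemma}\label{Alg}
Let $g$ be any metric, $P=Dg=P^\top+k\otimes\xi+\xi\otimes k$ and $z=P(\ell,\cdot)-\frac12(\mathrm{tr}_gP)k$. Then $Q=Q_2+Q_1+Q_0$, where $Q_0$ is quadratic in $Bg$, $Q_1$ is bilinear in $(P,Bg)$, and
\begin{equation}\label{Q2}
\begin{aligned}
(Q_2)_{ab}={}&\tfrac12\lambda P_{ac}P_b{}^c-\tfrac12z_az_b+k_{(a}P_{b)c}z^c\\
&-\tfrac14\big(\mathfrak b(P^\top,P^\top)+4\langle z,\xi\rangle-2\lambda\langle\xi,\xi\rangle\big)k_ak_b .
\end{aligned}
\end{equation}
Moreover, up to terms bilinear in $(P^\top,Bg)$,
\begin{equation}\label{Q1}
Q_1(e_i,e_j)=\tfrac12\xi(e_i)\,(B_jg)(\ell,\ell)+\tfrac12\xi(e_j)\,(B_ig)(\ell,\ell).
\end{equation}
\end{lemma}

{\bf Proof.} Put $E_{cab}=B_cg_{ab}$ and $\Theta_{ace}=\frac12(E_{cae}+E_{eac}-E_{ace})$. By \eqref{VF},
\[ t\partial_cg_{ab}=k_cP_{ab}+E_{cab},\qquad t\Gamma_{ace}=\tfrac12(k_cP_{ae}+k_eP_{ac}-k_aP_{ce})+\Theta_{ace}. \]
We substitute these in \eqref{Ricci} and sort the terms by their degree in $P$. With $p=P(\ell,\cdot)$, the quadratic part is
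\[ (Q_2)_{ab}=\tfrac12\lambda P_{ac}P_b{}^c-\tfrac12p_ap_b+k_{(a}P_{b)c}p^c-\tfrac14\langle P,P\rangle k_ak_b .\]
Replacing $p$ by $z+\frac12(\mathrm{tr}_gP)k$, we obtain
\[ (Q_2)_{ab}=\tfrac12\lambda P_{ac}P_b{}^c-\tfrac12z_az_b+k_{(a}P_{b)c}z^c-\tfrac14\mathfrak b(P,P)k_ak_b .\]
For $\Xi=k\otimes\xi+\xi\otimes k$ one has $\mathfrak b(P,\Xi)=2\langle z,\xi\rangle$ and $\mathfrak b(\Xi,\Xi)=2\lambda\langle\xi,\xi\rangle$. Expanding $\mathfrak b(P^\top,P^\top)=\mathfrak b(P-\Xi,P-\Xi)$ gives \eqref{Q2}.

For the linear part, we discard the terms containing $k_a$ or $k_b$, which do not contribute to $Q_1(e_i,e_j)$. What remains is
\[ P_a{}^d\ell^f(E_{fdb}-\Theta_{bfd})+(a\leftrightarrow b)=P_a{}^d\ell^f\Theta_{dfb}+(a\leftrightarrow b). \]
Finally,
\[ e_i^aP_a{}^d=e_i^a(P^\top)_a{}^d+\xi(e_i)\ell^d,\qquad\ell^d\ell^f\Theta_{dfb}\,e_j^b=\tfrac12(B_jg)(\ell,\ell). \]
This proves \eqref{Q1}. \qed

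\end{document}
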